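# Travelling waves in pipe flow whose friction excess persists at large Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three-dimensional travelling waves in a circular pipe are constructed, without computer assistance, for all large Reynolds numbers. Their friction factor exceeds the laminar one by a factor that stays away from one as $Re\to\infty$. They exist with $n$-fold rotational symmetry for every large $n$, and with phase speeds close to any value between zero and the centreline velocity. They consist of slightly twisted streaks and rolls, sustained by a weak wave through its critical layer.

---

Flow through a circular pipe becomes turbulent without the help of a linear instability, and the present picture of this transition rests on unstable travelling waves (TWs). Faisst and Eckhardt [1] and Wedin and Kerswell [2] computed TWs with $n$-fold rotational symmetry for small $n$. Pringle and Kerswell [3] found further families, some of them helical, and reached $Re=773$. At large $Re$ some families merge with the parabolic profile [4,5]. Others appear numerically to keep streaks of order one [5,6]. This is the prediction of the formal vortex–wave interaction theory [7], the large-$Re$ form of Waleffe's regeneration cycle [8].

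Existence proofs are recent and computer assisted. Five waves with Reynolds numbers between $1641$ and $1900$ are validated in [9]. Bian, Grenier, Iooss and Yang [10] obtain waves with eleven-fold symmetry for all large $Re$. These shrink onto the axis, their speed tends to the centreline velocity, and their relative friction excess decays like $Re^{-4/3}$. Here we prove that there are also waves that do not approach the laminar flow.

We consider
$$\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u=\nu\Delta\mathbf u-\nabla p,\qquad\nabla\cdot\mathbf u=0$$
in a pipe of radius one, with no-slip walls and a prescribed mean pressure gradient. Let $U_0$ be the mean velocity of the laminar flow with this gradient, and $Re=2U_0/\nu$. A solution with mean velocity $\bar U$ has $U_0/\bar U$ times the friction factor of the laminar flow with the same flux.

**Theorem.** *Let $I\subset(0,2)$ be an open interval. For every sufficiently large $n$ there are $\delta>0$ and $Re_0$ such that, for all $Re\ge Re_0$, there is a smooth solution $\mathbf u(r,\theta-\Omega t,x-ct)$ with*
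$$\bar U\le(1-\delta)U_0,\qquad c/\bar U\in I,\qquad \Omega=O(1/Re).$$
*It is periodic under a screw motion, its rotational symmetry is exactly $C_n$, and it has no continuous spatial symmetry.*

The construction uses two length scales. A weak streak of very short azimuthal wavelength leaves a small step in the mean profile. The step makes a long helical wave neutral, much as in Gill's mechanism [11]. The critical layer of this wave acts on the rolls as a stressed membrane [7] and regenerates the streak.

The difficulty is that the curvature of the parabolic profile makes the neutrality condition complex. We meet it by letting the streak twist and drift. We first solve this cycle in a planar limit, then prove estimates that are uniform in the viscosity, and close with a fixed point argument.

Choose $r_*$ with $2(1-r_*^2)\in I$, a large integer $q$, and $R=nq$. Rescale so that the pipe has radius $R/r_*$ and the laminar shear at $r=R$ is one. For fixed $q$ the new viscosity $\nu$ is proportional to $1/Re$. In the frame moving with speed $c$ put
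$$y=(R^2-r^2)/2R,\qquad z=R\theta+\nu\tau x+\nu\omega t,$$
with twist $\tau$ and drift $\omega$. We seek
$$\mathbf u=(U+\nu V_x)\mathbf e_x+\nu V'+\nu^{7/6}\Lambda u .$$
The functions $U,V_x$ and the transverse field $V'$ depend on $(y,z)$ and are $2\pi$-periodic in $z$. The wave $u$ has modes $e^{i(\kappa x+\mu z)}$ with
$$\kappa=j\alpha,\quad\mu=j\beta+l,\quad j\ne0,\qquad\beta=1/q,\quad\alpha=\gamma\beta .$$

Put $V=V'+\nu\tau V_x(r/R)\mathbf e_\theta$ and $\mathcal D=(\omega+\tau U)\partial_z+V\cdot\nabla$. We average over $x$ and split the axial equation in two:
$$\begin{aligned}
\mathcal DU&=\Delta U+2/R,&\operatorname{div}V+\tau\partial_zU&=0,\\
\mathcal DV+\nabla P&=\Delta V-\operatorname{div}\Sigma+O(\nu),&\mathcal DV_x&=\Delta V_x-\operatorname{div}\Sigma_x+O(\nu).
\end{aligned}\tag{1}$$
Here $\Sigma$ is the $x$-average of $\nu^{1/3}\Lambda^2u\otimes u$. The $O(\nu)$ terms contain at most two derivatives of the velocities and one of $P$ or $\Sigma$. At the wall $V$ and $V_x$ vanish, and $U$ is a constant, which defines $-c$.

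The laminar flow is $U=y$, and we write $U=y+S$. To flatten the critical surface we give the new coordinates $(y,z)$ to the point with old coordinates $(y-\chi S(y,z),z)$. The cutoff $\chi(y/R)$ equals one near $y=0$ and vanishes near the wall and on $r\le R/2$. Then $U=y+(1-\chi)S$. Averages over $z$ are denoted by $\langle\cdot\rangle$.

We will show in Lemma 8 that the wave exerts the force $-\partial_z(N\mathbf t)\delta(y)$, where $\mathbf t$ is the tangent of the critical curve. To first order $N=N_0(1+\mathcal N[S])$, with
$$\mathcal N[S]=\Big(\tfrac13\partial_yS+2\Delta^{-1}\,\mathrm{p.v.}\frac{\Delta S}{y}\Big)\Big|_{y=0}.$$
In the planar limit the linearization of (1) for the mode $e^{iz}$, with $v=V\cdot\nabla y$, is therefore
$$\mathcal LS=-v,\qquad\mathcal L\Delta v=-N_1\delta'+N_0S(0)\delta,\qquad N_1=N_0\mathcal N[S],\tag{2}$$
where $\Delta=\partial_y^2-1$ and $\mathcal L=i(\omega+\tau y)-\Delta$.

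**Lemma 1.** *For large $\tau$ there are real analytic functions $N_0\sim3\pi\tau/23$ and $\omega\sim(2\pi\tau^3)^{1/4}$ for which (2) has a solution with $N_1=1$. The first two equations determine $S$ for nearby $(N_0,\omega)$, and the zero of $N_0\mathcal N[S]-1\in\mathbb C$ is nondegenerate. Outside a countable set of $\tau$, the corresponding problems for $e^{ilz}$, $|l|\ge2$, have only the zero solution.*

*Proof.* Put $\hat S=-i\psi(\eta)$, $w=1+\eta^2$ and $[f]=\frac1{2\pi}\int f\,d\eta$. Then $\mathcal L=w+i\omega-\tau\partial_\eta$ and
$$\mathcal Lw\mathcal L\psi=N_1\eta+N_0[\psi],\qquad\mathcal N[S]=[\vartheta\psi],\qquad\vartheta=2w\arctan\eta+\eta/3 .$$
Let $T(h,f)=[h\,\mathcal L^{-1}w^{-1}\mathcal L^{-1}f]$. Integration along characteristics gives $T=\int_0^\infty e^{-i\omega s}G\,ds$ with
$$G=\frac{a\,e^{-s-\zeta/3}}{2\pi\tau}\int f(a\xi+a)\,h(a\xi-a)\,\Theta\,e^{-\zeta\xi^2}d\xi .$$
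Here $a=\tau s/2$, $\zeta=sa^2$ and $\Theta=\arctan(a\xi+a)-\arctan(a\xi-a)$.

For the functions used below, $G$ is analytic in $|\arg s|<\pi/6$, so we integrate along $\arg s=-\pi/12$. Let $|\omega|\asymp\tau^{3/4}$ and $|\arg\omega|<\pi/24$. The factor $e^{-i\omega s}$ then decays on the scale $|s|\asymp\tau^{-3/4}$, where $|a|\asymp\tau^{1/4}$ and $|\zeta|\asymp\tau^{-1/4}$. If $fh$ has total degree of growth $d\le3$, this gives
$$T(h,f)=O(\tau^{(d-6)/4}).\tag{3}$$

For $|a|\ge1$ use $\vartheta=\pi\eta|\eta|-\frac53\eta+O(1)$ and $\Theta\approx\pi1_{|\xi|<1}+2/(a(\xi^2-1))$. Each arctangent leaves a remainder $O(\min(|\eta|^{-1},|\eta|^{-3}))$. For $(h,f)=(\vartheta,\eta)$ the $\xi$-integral becomes
$$-\tfrac{4\pi^2}3a^3\big(1-\tfrac\zeta5\big)+2\pi a^2\big(\tfrac1\zeta+\tfrac{19}9\big)+O\big(|a^3\zeta^2|+|a^2\zeta|+|a\zeta^{-1/2}|\big).$$
For $|a|\le1$ one has $G=\frac12+O(|s|^{1/2})$. Hence, up to these errors,
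$$G=\tfrac12-\tfrac\pi{24}\tau^3s^4+\tfrac29\tau^2s^3+\tfrac\pi{180}\tau^5s^7,$$
and
$$T(\vartheta,\eta)=\frac1{2i\omega}-\frac{\pi\tau^3}{i\omega^5}+\frac{4\tau^2}{3\omega^4}+\frac{28\pi\tau^5}{\omega^8}+O(\tau^{-9/8}).\tag{4}$$
The same expansion gives
$$T(\eta,\eta)=-\frac{\tau^2}{2\omega^4}+O(\tau^{-9/8}),\qquad T(w,\eta)=\frac{\tau^3}{i\omega^5}+O(\tau^{-7/8}).\tag{5}$$

The determinant of (2) is
$$\big(1-N_0T(\vartheta,\eta)\big)\big(1-N_0T(1,1)\big)-N_0^2T(\vartheta,1)T(1,\eta).$$
For $N_0\asymp\tau$, (3) shows that it vanishes exactly when $1/N_0=T(\vartheta,\eta)+O(\tau^{-5/4})$. By (4), the imaginary part gives $\omega^4\sim2\pi\tau^3$ and the real part gives $1/N_0\sim23/(3\pi\tau)$. Cauchy's estimates allow us to differentiate the errors, so the zero is nondegenerate and analytic in $\tau$.

The determinant for mode $l$ is obtained by substituting $(N_0/l,\tau/l^2,\omega/l)$. For fixed $l\ge2$, (4) then gives $T(\vartheta,\eta)\sim(l-1/l)/(2i\omega)$, so the determinant is unbounded as $\tau\to\infty$. Being analytic in $\tau$, it has only isolated zeros. ∎

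The streak acts back on a long wave through two quadratic forms, the first of which is of Burns' type [12]:
$$\mathfrak B=\int\frac{\langle|\nabla S|^2\rangle}{(y-i0)^2}dy,\qquad\mathfrak E=-\int\Big\langle\frac{\Delta S}{y-i0}\,\Delta^{-1}\frac{\Delta S}{y-i0}\Big\rangle dy .$$
We evaluate them on $2\operatorname{Re}(Se^{iz})$, with $S$ from Lemma 1.

**Lemma 2.** *As $\tau\to\infty$, with constants $C_1,C_2>0$,*
$$\operatorname{Re}\mathfrak B\ge\frac{C_1}{\omega^2},\quad\operatorname{Re}\mathfrak E\ge-\frac{C_2}{\omega^2},\quad\operatorname{Im}\mathfrak B\sim-\frac1{2\pi\tau\omega},\quad\operatorname{Im}\mathfrak E\sim-\frac{31}{4\pi\tau\omega}.$$

*Proof.* By (3) and (5), $S(0)=O(\tau^{-5/4})$, $S'(0)\sim-1/(4\pi\tau)$ and $\Delta S(0)\sim1/(2\pi\omega)$. Use $(y-i0)^{-1}=\mathrm{p.v.}\,y^{-1}+i\pi\delta$, the positivity of $-\Delta^{-1}$ and the last equation of (2). With a star for complex conjugation, and all values taken at $y=0$,
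$$\operatorname{Im}\mathfrak B=4\pi\operatorname{Re}\big(S'^*(S''+S)\big),\qquad\operatorname{Im}\mathfrak E=-4\pi\operatorname{Re}\Big(\Delta S^*\Big(\frac1{2N_0}-\frac{S'}6\Big)\Big),$$
and $\operatorname{Re}\mathfrak E\ge-\pi^2|\Delta S|^2$. This proves the last three claims.

By (3), the finite parts of $\int S'/y^2$ and $\int S/y^2$ are $O(\tau^{-3/4})$ and $O(\tau^{-1})$. Hence
$$\operatorname{Re}\mathfrak B\ge2\int|S'-S'(0)|^2y^{-2}dy-O(\tau^{-7/4}).$$
Now $\hat v=i\varphi/w$ with $\varphi=\mathcal L^{-1}(\eta+N_0[\psi])$. The rotated contour gives $|\varphi|\lesssim|\eta|/(\omega+\eta^2)+\tau/\omega^2$, and $\varphi\sim-\tau/\omega^2$ for fixed $\eta$. So $v\sim v_0=-i\tau/2\omega^2$ uniformly as $y\to0$.

Put $y=-\omega/\tau+\tau^{-1/3}Y$ and $\tilde S=\tau^{2/3}S/v_0$. Then $(iY-\partial_Y^2+\tau^{-2/3})\tilde S=-1+o(1)$ on $|Y|<1$. Testing with one odd and one even function shows that $\|\partial_Y\tilde S\|_{L^2(-1,1)}$ is bounded below. On this interval $S'(0)$ is negligible, so the integral is at least a constant times $|v_0|^2\tau/\omega^2\asymp\omega^{-2}$. ∎

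We can now fix the twist. Choose $\gamma_0\ge3$ with $\gamma_0^2C_1\ge4C_2$, and put
$$\mathfrak C=\gamma^2\mathfrak B+\mathfrak E,\qquad\Phi(\gamma)=-(1+\gamma^2)^{3/2}\operatorname{Im}\mathfrak C/\operatorname{Re}\mathfrak C,\qquad\gamma_0\le\gamma\le2\gamma_0 .$$
By Lemma 2, $\Phi$ is positive and tends to zero as $\tau\to\infty$. Between the two ends of the interval its first factor grows at least sevenfold, $|\operatorname{Im}\mathfrak C|$ grows, and $\operatorname{Re}\mathfrak C$ grows at most fivefold. So for every large $n$ there is a non-exceptional $\tau$ with
$$1.05\,\Phi(\gamma_0)<\pi/n<\Phi(2\gamma_0)/1.05 .\tag{6}$$
From now on $n$ and $\tau$ are fixed. We take $q$ large and then $\nu$ small.

The linear estimates need a norm that distinguishes wave fronts tilted with the shear from those tilted against it. The idea is that of radial point estimates [13]; resolvent bounds around streaks in other norms are in [14]. For a mode with $\kappa>0$ let
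$$k^2=\kappa^2+\mu^2,\qquad\ell_\kappa=(\nu/\kappa)^{1/3},\qquad\varrho=\min\{1,\lambda(|y|+\ell_\kappa)\},$$
where $\lambda>0$ is a scale. Define
$$\|f\|_\lambda=\inf\big\{\|\hat f_1\|_{L^1}+\lambda^{1/2}\|f_1\|_2+\lambda^{1/2}\|\varrho^{-8/5}f_2\|_2\big\}$$
over all splittings $f=f_1+f_2$ with $\hat f_1$ supported in $\eta\le0$. Three properties will be used.

- Multiplication by $a$ has norm $\lesssim\|a\|_\infty+\lambda^{-3/2}\|a''\|_{L^2(|y|<1/\lambda)}$. To see this, match $a(0)$ and $a'(0)$ by a combination of $(1+i\lambda y)^{-1}$ and $(1+i\lambda y)^{-2}$, and apply Hardy's inequality to the rest.
- One has $\|f\|_\lambda\lesssim\max\{(\lambda/\lambda')^{1/2},(\lambda'/\lambda)^{11/10}\}\|f\|_{\lambda'}$.
- Replacing $\|\hat f_1\|_{L^1}$ by $\|f_1\|_\infty$ and dropping the support condition gives a *coarse norm*. It is stable under conjugation and bounded multipliers. It controls $\|f\|_\lambda$ up to the factor $1+(\lambda\ell_\kappa)^{-11/10}$.

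For vectors, the $x$ component is multiplied by $\kappa/\lambda$ before the norm is taken. With $v=u\cdot\nabla y$, the laminar operator and its solution norm are
$$L_0u=i\kappa yu+v\mathbf e_x+\nabla p-\nu\Delta u,\qquad\nabla\cdot u=0,$$
$$|\!|\!|u|\!|\!|_\lambda=\|\kappa yu\|_\lambda+\|\nu\nabla^2u\|_\lambda+\|\nabla p\|_\lambda+\|\kappa v/\lambda\|_\lambda .$$

**Lemma 3.** *If $kR$ is large, the no-slip problem $L_0u=f$ is uniquely solvable, and $|\!|\!|u|\!|\!|_k\le C\|f\|_k$. The threshold and $C$ depend only on $r_*$.*

*Proof.* Consider first Couette flow on the line, scaled to $k=1$. Let $\mathcal A=iy-\epsilon(\partial_y^2-1)$ with $\epsilon=(k\ell_\kappa)^3$. The solution of $\mathcal Ag=f_1$ is
$$\hat g(\eta)=\int_\eta^0e^{-\epsilon\int_\eta^\xi w}\hat f_1(\xi)\,d\xi,\qquad\eta\le0 .$$
Thus $\|\hat g\|_\infty$, $\|\epsilon w\hat g\|_{L^1}$ and $\|\partial_\eta\hat g\|_{L^1}$ are at most $2\|\hat f_1\|_{L^1}$.

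The semigroup of $\mathcal A$ has norm at most $e^{-\epsilon s^3/12}$. Expanding $\|\mathcal Ag\|_2^2$ therefore gives
$$\|(|y|+\epsilon^{1/3})g\|_2+\epsilon\|g\|_{H^2}\lesssim\|\mathcal Ag\|_2 .$$
This persists with any fixed power of $\varrho$ as a weight. Indeed, the commutator is small once $\varrho$ is smoothed and $\ell_\kappa$ in it is replaced by a large multiple.

With $\phi=(\kappa f_x+\mu f_z)/k$, the scaled normal velocity satisfies
$$v''-v=-\mathcal A^{-1}(i\phi'+f_y).\tag{7}$$
For data of type $f_1$ this gives $w|\hat v|\le\int_\eta^0(|\xi||\hat\phi|+|\hat f_y|)\,d\xi$, which bounds $\hat v$ in $L^1\cap L^2$.

For data of type $f_2$ use $\mathcal A^{-1}\partial_y=\partial_y\mathcal A^{-1}+i\mathcal A^{-2}$. The right side of (7) is then the derivative of a function in $\varrho^{3/5}L^2$ plus a function in $\varrho^{-2/5}L^2$. By Hardy's inequality, $v$ is a linear function plus an element of $\varrho^{8/5}L^2$ near zero. So $\|v\|_1\lesssim\|f\|_1$ in both cases. The same argument bounds $\nabla p$ from $\Delta p=\nabla\cdot f-2iv$, and the bounds for $\mathcal A^{-1}$ give the rest.

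In the pipe, cut the solution at $|y|\asymp L/k$, where $1\ll L\ll kR$. Restore the divergence condition by a field tangent to $y=\text{const}$. The commutators are $O(1/L)$ times the solution norm. The inner part solves the Couette problem up to coefficients of size $L/kR$.

For the outer part the norms are $L^2$ norms, and the term $v\mathbf e_x$ is $O(1/L)$. If $\kappa\le k/2$, solve the scalar Dirichlet problem $(i\kappa y-\nu\Delta)u_x^0=f_x$ and subtract the solenoidal field $u_x^0(\mathbf e_x-\kappa r\mathbf e_\theta/\mu R)$. The remaining force then has unweighted norm $\lesssim\|f\|_k$, as it has anyway for $\kappa>k/2$. Testing with $i\kappa yu$ gives
$$\|\kappa yu\|_2\lesssim\|f\|_2+L^{-1}(\|\nabla p\|_2+\|\nu\nabla^2u\|_2).$$
The $H^2$ estimate for the Stokes problem [15] bounds the bracket by $\|f\|_2+\|\kappa yu\|_2$. All errors are absorbed for large $L$, and Fredholm's alternative gives existence. ∎

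We record what the bounds for $\mathcal A^{-1}$ say about a mode with $|\!|\!|u|\!|\!|_\lambda=1$, where $\lambda=\max(k,1)$ and constants may depend on $q$:
$$\|u\|_\lambda\lesssim\frac1{\kappa\ell_\kappa(1+\lambda\ell_\kappa)^2},\qquad\|\partial_yu\|_\lambda\lesssim\frac1{\kappa\ell_\kappa^2},\qquad\|v\|_\lambda\lesssim\frac\lambda{\kappa(1+\lambda\ell_\kappa)^3}.\tag{8}$$
Put $\ell=\nu^{1/3}$. Up to fixed powers of $\lambda$, and away from the axis,
$$|u|\lesssim\frac1{|y|+\ell}+\ell^{-3/4},\qquad|\partial_yu|\lesssim\ell^{-9/4},\qquad|v|\lesssim|\log\ell|,\qquad\|\partial_yu\|_2\lesssim\ell^{-3/2}.\tag{9}$$
The parts of type $f_2$ are estimated by Sobolev's inequality on intervals of length $(\nu/(|y|+\ell))^{1/2}$. The bound on $v$ comes from $\nabla\cdot u=0$. Near the axis $\|u\|_\infty+\|\nabla u\|_2\lesssim\nu^{-1/2}$.

A long mode responds strongly to forces of width one, but only in one direction. Fix a smooth bump $b\ge0$ supported in $1<y<2$, and let $m=(1+y^2)^{1/2}$.

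**Lemma 4.** *Let $k\le1$, $\kappa\ge k/2$, $kR$ large and $\nu$ small. There is a linear functional $E$, with $|E(f)|\lesssim\kappa^{-1}\|m^3f\|_1$, such that the solution of $L_0u=f-E(f)b\,\mathbf e_x$ has norm $\lesssim k^{-1/10}\|m^3f\|_1$. The norm is that of the sum of the spaces with $\lambda=1$ and $\lambda=k$, and the part with $\lambda=1$ decays like $m^{-2}$.*

*Proof.* Now let $\mathcal A=iy-\ell_\kappa^3\partial_y^2$, $h=\mathcal A^{-1}1$ and $\phi=\kappa f_x+\mu f_z$. Set $E=\int h'\phi\big/\!\int h'\kappa b$. Parts of type $f_1$ do not contribute, and $|h'|\lesssim(|y|+\ell_\kappa)^{-2}$, which gives the bound on $E$.

After the subtraction, $\mathcal A^{-1}\phi'$ has integral zero. Its first moment vanishes too, since $\mathcal A^{-1}y=-i$. So $\kappa v''=-i\mathcal A^{-1}\phi'$ has a solution that decays like $m^{-3}$, and it is bounded as in (7). Put
$$\kappa u_z=\mathcal A^{-1}f_z,\qquad p'=f_y-\kappa\mathcal Av,$$
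and take $u_x$ from the divergence condition. Since $\kappa(\mathcal Av)'=2i\kappa v-i\phi$, the function $p'$ decays like $m^{-2}$ and $p$ is bounded. This solves the planar problem without its tangential pressure gradient and tangential viscosity.

Cut the solution off at $|y|\asymp1/k$. The curvature term in the $x$ equation is $O(1/kR)$ in the norm $\|m^3\cdot\|_1$ and is removed by iteration. All other errors are $O(k^{-1/10})$ in $\|\cdot\|_k$, the largest being $kp$. Lemma 3 removes them. ∎

Forces on a long mode will be measured in the sum of the norms $\|m^3\cdot\|_1$ and $\|\cdot\|_k$. The second part is handled by Lemma 3 directly.

For the mean flow $X=(S,V,P)$ the nonzero modes have the norm
$$\sum_{l\ne0}|l|^{20}\big(\|m^4S_l\|_{H^3}+\|m^4V_l\|_{H^1}+\|m^4P_l\|_{L^2}\big).$$
Here $S_l$ includes the factor $e^{ilz}$, and the norms are taken over the cross section with measure $dy\,dz$. We measure $V_x$ like $V$, with the additional factor $(\ell+1/|l|)^{1/2}$.

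For the zero modes we set $S_0(0)=0$ and write the swirl as $W(y)\,r\mathbf e_\theta$. We measure $\nabla S_0$, $r\nabla W$, the radial velocity and $\nabla V_{x,0}$ in the corresponding weighted norms, and $\nabla P_0$ in $H^{-1}$.

**Lemma 5.** *For $l\neq0$ the laminar linearization of the equations for $X$ has an inverse that is bounded uniformly in $l$ and large $R$. The data lie in $m^{-4}H^1_0$ for the $U$ equation, in $m^{-5}H^{-1}+m^{-4}L^2$ for the $V$ equation, and in $m^{-5}L^2$ for the divergence. The same holds with the linear membrane force included, if $N_{\pm1}$ is treated as prescribed and $(N_0,\omega)$ is near the point of Lemma 1. The solutions converge to the planar ones as $R\to\infty$.*

*Proof.* A Stokes problem, with the weighted energy estimate, removes the $H^{-1}$ force and the divergence at the cost of one power of $m$. What remains is Lemma 3 with $\kappa=\nu\tau l$ in the limit $\nu\to0$, with $y$ shifted by $\omega/\tau$. There the norms are $L^2$ norms. The weight $(L^2+y^2)^2$ may be inserted, because its commutators are $O(1/L)$.

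The scalar equation for $S$ now has data in $H^1_0$. Testing it with $\Delta^2S$, with the weight, gives the $H^3$ bound. Weak limits as $R\to\infty$ solve the planar problem, whose solution is unique. The membrane force has rank two on each mode and norm $O(1/|l|)$. The finitely many remaining determinants do not vanish, by Lemma 1. ∎

Let $X^*$ be the solution with $N_{\pm1}=1$, and $S^*$ its streak. We let the amplitude $A$ range over an interval, specified below, on which $A^2\asymp1/q$. For small $\delta_1$ let $\mathcal K$ be the set of mean flows such that

- the nonzero modes are within $\delta_1A$ of $AX^*$;
- $\partial_yS_0$ is within $C\delta_1A^2$ of $-A^2\langle|\nabla S^*|^2\rangle$;
- the other zero modes of $X$ are at most $CA^2$, and $V_x$ is at most $C_q$.

The constants will come from the last step of the proof. Below, $o(1)$ denotes a quantity whose upper limit as $\nu\to0$ tends to zero as $q\to\infty$, uniformly on $\mathcal K$.

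We represent the wave by its contravariant components multiplied by the Jacobian $J$ of the flattening. This leaves the divergence condition unchanged. Let $g^{ij}$ be the inverse metric and $\mathsf a=Jg^{-1}$. The linearized operator is
$$i\kappa Uu+(u\cdot\nabla U)\mathbf e_x+\mathsf a\nabla p-\nu g^{ij}\partial_i\partial_ju+\nu\,(\text{lower order})=:(L_0-\mathcal P)u .$$
We sum the norms of all modes, for forces and for solutions, with the weights $\lambda^{21}(1+\ell\lambda)^{-3/2}$. Negative $j$ are obtained by conjugation. A harmonic is *long* if $j\alpha\le\frac12$. Its mode $l=0$ is then measured as in Lemma 4. All other modes have $k\ge\frac12$.

**Lemma 6.** *For small $\nu$, $\|\mathcal P\|\le CA$ on $\mathcal K$, with $C$ independent of $q$ and $j$.*

*Proof.* The main terms are $\nabla p$ and $\nu\nabla^2u$ times coefficients that contain a factor $\nabla S$ or $S/R$. These lie in $H^2$, so their multiplier norms are summable with the weight $|l|^{21.5}$. The spare half power pays for the change of scale when the coefficient has the higher frequency.

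The decay of $\nabla S$ takes the long mode to the scale $\lambda=1$, and it supplies the factor $m^{-3}$ for forces on the long mode. The coefficient $S_0/R$ does not decay, but it has norm $O(A)$ on both scales. The terms with $U-y$ are supported where $|y|\gtrsim R$ and are controlled by $\kappa yu$.

The remaining terms have the form $\nu a\nabla u$ with $a\in H^1$, or $\nu au$ with $a\in L^2$. Here $a$ is made of $V$, $V_x$, the twist, and derivatives of the metric. In the first case write $a=a(0)+O(|y|^{1/2})$. In the second put $u$ in $L^\infty$. By (8) and (9), both terms are $O(\ell^{2/5})$ for fixed $q$.

If $a$ has the higher frequency, it lacks at most $3/2$ derivatives. For $\lambda\le1/\ell$ these cost no more than the factor $\varrho^{-8/5}$ that is saved. For $\lambda>1/\ell$ the weight $(1+\ell\lambda)^{-3/2}$ supplies them. Near the axis the same count gives $O(A)$. Derivatives of $V_x$ enter either the $x$ equation, where the factor $\kappa/\lambda$ makes up for its weaker norm, or with a further factor $\nu$. ∎

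Harmonics that are not long are now inverted by a Neumann series. For a long harmonic let $\mathcal R$ be the solution operator of Lemmas 3 and 4. With $k$ the wavenumber of its long mode, put
$$e=kL_0^{-1}(b\,\mathbf e_x),\qquad Z=(1-\mathcal R\mathcal P)^{-1}e .$$
Then $\|e\|\lesssim k^{-1/10}$ and $\|Z-e\|\lesssim Ak^{-1/5}=o(1)$. Moreover
$$(L_0-\mathcal P)Z=F_j\,b\,\mathbf e_x,\qquad F_j=k-E(\mathcal PZ).\tag{10}$$
The operator $L_0-\mathcal P$ is invertible when $F_j\ne0$.

To evaluate $F_j$ we need the inviscid laminar pressure. Let $g=1-2y/R$, and let $\Pi$ solve
$$(g\Pi'/y^2)'=(\kappa^2+\mu^2/g)\Pi/y^2$$
on both sides of zero, with $\Pi(0)=1$, regular on the axis, and $\Pi'=0$ at the wall. Each one-sided problem is coercive. Define
$$D_j=\int\frac{g\Pi'^2+(\kappa^2+\mu^2/g)\Pi^2}{(y-i0)^2}\,dy .$$
The residue gives $\operatorname{Im}D_j=2\pi\mu^2/R$. As $kR\to\infty$, $\Pi$ tends to $(1+k|y|)e^{-k|y|}$ on the scale $1/k$, with continuous dependence of its Frobenius coefficients at zero. Hence $\operatorname{Re}D_j/k^3\to-2$. We take $n$ so large that the relative error is below one percent.

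**Lemma 7.** *For bounded $j$,*
$$F_j/k=1+A^2\mu^2\mathfrak C/D_j+O(\delta_1)+o(1),\tag{11}$$
*with $\mathfrak C$ evaluated at the current $(N_0,\omega)$. For all long harmonics $F_j/k=1+O(1/j)+o(1)$. For $j=1$, the pressure of every inviscid limit of $Z$ satisfies*
$$\partial_zp|_{y=0}=p_\circ e^{i\beta z}\big(1+(S_y+G)|_{y=0}+o(A)\big),\qquad\Delta G=\frac{\Delta S}{y-i0}.\tag{12}$$
*Here $p_\circ$ is a constant, $S$ stands for its nonzero modes, and the error is summable with the weight $|l|^{20.5}$.*

*Proof.* Along any sequence $\nu\to0$ in $\mathcal K$ we may assume weak convergence of every mode and of both parts of its splitting. The operator $\mathcal A^{-1}$ tends to division by $i(y-i0)$. Integration against $(y-i0)^{-2}$ is weakly continuous on these spaces. It acts on $f_1$ by a shift of the contour, and on $f_2$ directly because $|y|^{-2/5}$ is locally square integrable. The viscous terms tend weakly to zero. Eliminating the velocity gives
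$$\nabla\cdot\frac{\mathsf a\nabla p-F_jb\,\mathbf e_x}{(U-i0)^2}=0 .$$

Test this with $\Pi^\dagger=\Pi e^{-i(\kappa x+\mu z)}$. Let $p_0$ be the long mode of $p$, and $\mathsf a_0$ the laminar value of $\mathsf a$. Up to $o(kA^2)$ from the region $|y|\gtrsim R$,
$$D_jp_0(0)+\int\frac{\langle(\mathsf a-\mathsf a_0)\nabla p\cdot\nabla\Pi^\dagger\rangle}{(y-i0)^2}dy=-i\kappa F_j\int\frac{b\Pi}{y^2}dy .\tag{13}$$

In the laminar case the same identity proves uniqueness of the limit. It also shows that the pressure of $e$ is $p_*\Pi$ with $|p_*|\asymp1/k$, up to a correction of gradient $O(k^2)$. Its gradient is therefore $ip_*(\kappa,0,\mu)+O(km)$. Since $Z-e=o(1)$, we have $p_0(0)=p_*(1+o(1))$. The other modes are the laminar response to this explicit gradient, up to $O(A^2k^{-1/5})$. So they are $O(A)$, and the second term of (13) is $O(kA^2)$. As $A^2/k\asymp1/j$, this gives the bound for all $j$.

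For bounded $j$ we have $k\to0$. By Lemma 3 each short mode then tends to the Couette solution. In that limit
$$\mathsf a^{xx}=\mathsf a^{zz}=1-S_y,\qquad\mathsf a^{yz}=S_z,\qquad\mathsf a^{yy}=(1+S_z^2)/(1-S_y).$$
Write $p=p_*e^{i\mu z}(1+i\mu p_1)$. Equation (7) and the pressure equation give
$$\partial_yp_1=yG_z-S_z,\qquad\partial_zp_1=S_y+G-yG_y .$$
This is (12). The tail in $l$ is uniformly small because the wave is bounded with the weight $|l|^{21}$.

To leading order, the second term of (13) is
$$p_*\int\frac{-k^2\partial_yS_0+\mu^2\langle S_z\partial_yp_1-S_y\partial_zp_1\rangle}{(y-i0)^2}\,dy .$$
The first part gives $k^2A^2\mathfrak B$ by the definition of $\mathcal K$. One integration by parts turns the second into $\mu^2A^2(\mathfrak E-\mathfrak B)$. Their sum is $A^2\mu^2\mathfrak C$. Dividing (13) by its laminar version gives (11). ∎

We now specify the amplitude by
$$A^2=\rho\,|D_1|/(\beta^2|\mathfrak C|),\qquad\tfrac12\le\rho\le\tfrac32 .$$
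For $j\ge2$ the second term of (11) has modulus at most $1.6/j$. Hence all harmonics except the fundamental are invertible, uniformly for small $\nu$.

**Lemma 8.** *For small $\nu$ and a suitable $\Lambda$, the full wave equation with the additional force $Fb\,\mathbf e_x$ in the fundamental has a solution $u=Z+\text{c.c.}+O(\ell^{3/20})$, with $F=F_1+O(\ell^{3/20})$. Its force on the nonzero modes of $V$ is the linear membrane force of (2), up to $o(A)$ in the data norm of Lemma 5. Its force on $V_x$ is bounded independently of $\nu$.*

*Proof.* Constants may depend on $q$. In the nonlinear term put the factor of lower frequency in $L^\infty$, using (9). The powers of its frequency are absorbed by the weights. Put the other factor in the coarse norm, using (8). This gives:

- $\ell^{-31/10}$ for terms with a derivative in $x$ or $z$, or on the metric;
- $\ell^{-31/10}|\log\ell|$ for $v\,\partial_yu$ if $v$ has the lower frequency;
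- $\ell^{-9/4-11/10}=\ell^{-67/20}$ for $v\,\partial_yu$ otherwise;
- $\|u\|_{L^4}\|\nabla u\|_{L^4}\lesssim\ell^{-3}$ near the axis.

The nonlinear term carries the factor $\nu^{7/6}=\ell^{7/2}$, so it has bilinear norm $O(\ell^{3/20})$. The contraction principle gives $u$. In the fundamental we invert with $(1-\mathcal R\mathcal P)^{-1}\mathcal R$, which changes only $F$.

Near the axis we need a better bound for the stress. Collect in $f$ the terms with a factor $\nu$ or $\nu^{7/6}$, other than $\nu\Delta u$. Since $\Delta p=\nabla\cdot f-2i\kappa u\cdot\nabla U$, the gradient $\nabla p$ is locally a bounded $H^1$ field plus a field of size $\|f\|_2$. As $|U|\ge1$ there, the momentum equation gives, on a smaller disc and up to logarithms,
$$\|u\|_\infty+\|\nabla u\|_2\lesssim1+\nu^{-1/2}\|f\|_2 .$$
The crude bounds give $\|f\|_2\lesssim\nu^{1/6}$, and one repetition gives $\|f\|_2\lesssim\nu^{1/2}$. After interpolation with the weights, the factor of lower frequency is $O(\nu^{-1/4})$. So $\Sigma\to0$ in $L^2$ near the axis.

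Elsewhere, for bounded $\kappa$, the bounds for $\mathcal A^{-1}$ give
$$\|u^z\|_2\lesssim\ell^{-1/2}(1+\ell\lambda)^{-5/2},\qquad\|v\|_\infty\lesssim\lambda|\log\ell| .$$
Together with (8), these show that the components of $\Sigma$ with an index $y$ are $O(\ell^{1/2}|\log\ell|)$ in $L^2$. The component $\Sigma^{zz}$ is bounded in $L^1(dy)$ with the weight $|l|^{21}(1+\ell|l|)$. Its force needs only $|l|^{20.5}$, so the tail in $l$ is uniformly small. The component $\Sigma^{xz}$ loses one more power of $|l|$, which the norm of $V_x$ allows for.

It remains to identify the limit of $\Sigma^{zz}$. Put $y=\ell Y$, and let $u_t$ be the velocity of $Z$ along the critical curve. By (9), $\ell u_t$ is precompact in $L^2(dY)$, mode by mode. The $y$ equation shows that the normal pressure gradient vanishes in the layer. The limit $\tilde u$ therefore solves
$$(i\alpha Y-|\nabla U|^2\partial_Y^2)\tilde u=-\partial_sp|_{y=0},$$
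where $s$ is arclength. Scaling this equation shows that $\Sigma$ tends to a membrane stress $N\,\mathbf t\otimes\mathbf t$ on the critical curve, with
$$N=2\|(iY-\partial_Y^2)^{-1}1\|_2^2\;\Lambda^2\alpha^{-5/3}|\partial_sp|^2|\nabla U|^{-5/3}.$$
This is the stress formula of Hall and Smith [7].

Choose $\Lambda$ so that $e$ alone would give $N=N_0$. By (12), the relative variation of $N$ is $2S_y+2\operatorname{Re}G-\frac53S_y=\mathcal N[S]$, up to $o(A)$. Since $\mathbf t=\mathbf e_z-S_z\mathbf e_y+O(A^2)$, the force is the one used in (2). ∎

*Proof of the Theorem.* Given a mean flow in $\mathcal K$, compute the wave by Lemma 8 and insert it in (1). Keep the linear terms of Lemma 5 on the left, with $N_{\pm1}$ replaced by $A$, and evaluate all other terms on the given flow. Solving defines a new mean flow.

For the nonzero modes, the terms produced by advection and by the flattening are $O(A^2)$ in the data norms, since $H^1$ is an algebra in one variable. Those that lie only in $H^{-1}$, and those in the divergence, contain two decaying factors or a factor $1/R$. This provides the extra power of $m$. The terms in the $U$ equation vanish at the wall. The $O(\nu)$ terms are at most $C_q\nu\ell^{-1/2}$. The new nonzero modes are therefore $AX^*+o(A)$.

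The zero modes are obtained by one integration, from the fluxes of mass, axial momentum and angular momentum through the curves $y=\text{const}$, and from the radial balance. Each nonlinear term in these fluxes contains a decaying factor, because constant $S_0$ and $W$ solve the equations exactly. The uniform part of the membrane only adds a step $O(1/R)=O(A^2)$ to $P_0$. So the zero modes are $O(A^2)$.

Where $\chi=1$, $U$ is constant on these curves and has no convective flux. There the first equation of (1) reads $\langle\mathsf a^{yy}S_y+\mathsf a^{yz}S_z\rangle=0$, that is,
$$\partial_yS_0=-\langle|\nabla S|^2\rangle+o(A^2).\tag{14}$$
The equation for $V_x$ is linear in $V_x$, with a perturbation $O(A)$ and a bounded force. With suitable $C$ and $C_q$, the map thus takes $\mathcal K$ into itself.

A fixed point solves the unforced equations if
$$N_0\mathcal N[S_1]/A-1=0,\qquad F=0 .\tag{15}$$
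These are four real equations for $(N_0,\omega,\rho,\gamma)$. Let $(N_0,\omega)$ range over a small parallelogram around the point of Lemma 1. By nondegeneracy we can choose it so that the real and imaginary parts of the first expression have opposite signs on opposite sides. This remains true if $\delta_1$ is small compared with its size.

By (11), $F/k=1-\rho e^{i\varphi}$ up to small errors, where $\varphi=\arg\mathfrak C-\arg(-D_1)$ is small. So $\operatorname{Re}F$ changes sign between $\rho=\frac12$ and $\rho=\frac32$. To within about one percent,
$$-\tan\arg(-D_1)=\frac{\pi}{n(1+\gamma^2)^{3/2}} .$$
By (6), $\varphi$ and hence $\operatorname{Im}F$ change sign between $\gamma_0$ and $2\gamma_0$. To preserve these signs we choose first the parallelogram, then $\delta_1$, then $q$, and finally $\nu$.

Regard the deviations from the centre of $\mathcal K$ as the unknowns. They form a convex set that is compact for weak convergence of the modes. For fixed $\nu$ the map and the expressions (15) are continuous in this topology, because weak limits can be taken in the equations and their solutions are unique.

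Update each of the four parameters by subtracting the corresponding expression, with the appropriate sign, and projecting back onto its interval. The Schauder–Tychonoff theorem gives a fixed point of the combined map. The sign conditions exclude the faces, so (15) holds. The result is a weak solution of the Navier–Stokes equations that is steady in a translating and rotating frame, and it is smooth by elliptic regularity.

The azimuthal wavenumbers of this solution are $n(j+ql)$. The modes $(j,l)=(1,0)$ and $(0,1)$ are both present. Hence the rotational symmetry is exactly $C_n$, and there is no continuous spatial symmetry. The shift $x\to x+2\pi/\alpha$ at fixed $z$ is the screw motion, and $\Omega=O(\nu)$.

By (14), the mean profile inside the critical radius is lower than the laminar one by
$$A^2d\,(1+O(\delta_1)+o(1)),\qquad d=\int\langle|\nabla S^*|^2\rangle\,dy>0 .$$
This region is the fraction $r_*^2$ of the cross section, and $U_0=R/4r_*^2$. Thus
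$$1-\bar U/U_0=\frac{4r_*^4A^2d}{R}\,\big(1+O(\delta_1)+o(1)\big),$$
which is bounded below independently of $\nu$. Finally, $c/\bar U=2(1-r_*^2)+O(A^2/R)$ lies in $I$ for large $q$. ∎

The table collects the sizes of the parts of these states as $Re\to\infty$, for fixed $n$ and in units of the pipe radius and $U_0$.

| quantity | size |
|---|---|
| streaks, relative friction excess | order one |
| rolls, twist, rotation rate | $O(Re^{-1})$ |
| wave, root mean square | $O(Re^{-1})$ |
| thickness of the critical layer | $Re^{-1/3}$ |

These are the scalings of vortex–wave interaction theory, which is thereby justified for one class of pipe flows. The waves in [1] all travel faster than the mean flow. The theorem shows that this is not a general constraint, since $c/\bar U$ can be arbitrarily small.

The present states differ from those of [1] in that they rotate slowly and lack the shift-and-reflect symmetry. The constants $\delta$ and $Re_0$ and the smallest admissible $n$ have not been evaluated, so the proof does not lower the numerical onset at $Re=773$, and it does not address stability. The friction excess obtained here is small. Whether there are TWs whose friction grows without bound relative to the laminar law, as that of turbulent flow does, is not decided by this construction.
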